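\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\AssA}{$(\mathrm{A})$}
\newcommand{\AssR}{$(\mathrm{R})$}
\newtheorem*{assR}{Assumption \AssR}

\DeclareMathOperator{\Kern}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}

\newcommand{\Heis}{\mathrm{H}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vecU}{\mathbf{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lie}{\mathfrak}
\newcommand{\fst}{\lie{v}}
\newcommand{\ctr}{\lie{z}}

\begin{document}
\title[A short proof of a multiplier theorem]{A short proof of the multiplier theorem on Heisenberg--Reiter and related groups}
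\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a class of sublaplacians $L$ on $2$-step stratified groups, Martini proved that a Mihlin--H\"ormander condition of order greater than half the topological dimension makes $F(L)$ of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$. We give a short proof of this theorem. The exponent in Mehler's formula is an average of resolvents of skewsymmetric matrices, and an elementary perturbation bound for these resolvents replaces the analysis of Laguerre expansions. The argument only requires the matrices to have constant rank. It therefore applies to every homogeneous sublaplacian on a Heisenberg--Reiter or M\'etivier group.
\end{abstract}

\maketitle

\section{Introduction}

A homogeneous sublaplacian $L$ on a stratified Lie group $G$ is nonnegative and selfadjoint, so each bounded Borel function $F$ defines a bounded operator $F(L)$ on $L^2(G)$. To pass from $L^2$ to $L^p$ one requires some smoothness of $F$, usually measured by
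\[
\|F\|_{MW_2^s} = \sup_{t>0} \|F(t\cdot)\,\psi\|_{W_2^s}.
\]
Here $W_2^s$ is the $L^2$ Sobolev space of order $s$ on $\R$, and $\psi \in C_c^\infty(0,\infty)$ is a fixed nonzero cutoff. Christ \cite{christ} and Mauceri and Meda \cite{mauceri_meda} obtained weak type $(1,1)$ and $L^p$ bounds, $1<p<\infty$, when this norm is finite for some $s>Q/2$, where $Q$ is the homogeneous dimension of $G$.

On Heisenberg groups $Q$ can be replaced by the smaller topological dimension $d$, as M\"uller and Stein \cite{mueller_stein} and Hebisch \cite{hebisch} discovered. On no $2$-step group can one go below $d/2$ \cite{mm_gafa}. According to a recent preprint of Yang \cite{yang}, there are $2$-step groups for which $s>d/2$ is not enough, so positive results need a hypothesis on $G$ and $L$.

After the free group $N_{3,2}$ had been treated in \cite{mm_n32}, Martini \cite{martini_hr} found such a hypothesis which allows degenerate commutator forms. His model is the Heisenberg--Reiter group $\Heis_{d_1,d_2}$, of dimension $d=d_1d_2+d_1+d_2$. Its Lie algebra has a basis $X_{k,j},Y_j,U_k$, where $1\le j\le d_1$ and $1\le k\le d_2$, and the nontrivial brackets are $[X_{k,j},Y_j]=U_k$. For these groups the result proved below is the following.

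\begin{thm}\label{thm:hr}
Let $L$ be any homogeneous sublaplacian on $\Heis_{d_1,d_2}$, and let $s>d/2$. If $\|F\|_{MW_2^s}<\infty$, then $F(L)$ has weak type $(1,1)$ and is $L^p$-bounded for $1<p<\infty$.
\end{thm}

In \cite{martini_hr} this is proved for sublaplacians which do not couple different values of $j$. Theorem~\ref{thm:main} in the next section contains both Theorem~\ref{thm:hr} and the general result \cite[Theorem 2]{martini_hr}.

Our main purpose is to simplify the proof. In \cite{martini_hr}, and in the later development \cite{mm_plms} of the method, the kernel of $F(L)$ is expanded in Laguerre functions by means of representation theory, and the expansion is differentiated repeatedly in the central frequency $\eta$. One then has to classify the resulting terms, restore orthogonality between Laguerre functions and mismatched weights, and convert finite differences into derivatives of $F$.

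None of these steps occurs here. We write $F(L)$ as a superposition of the operators $e^{-zL}$ with $\re z=1$. By Mehler's formula, the Fourier transform of the kernel of $e^{-zL}$ is a Gaussian in the first-layer frequency. Its matrix is an average of resolvents, and a perturbation bound shows that the Gaussian still decays when $\eta$ is moved by a small multiple of $|\eta|/|z|$ into the complex domain. Cauchy's inequalities then control all the derivatives at once. The bounds lose a fixed power of $|z|$, but this does no harm, because they serve only to locate the kernel. Its size comes from an unweighted $L^2$ estimate, which follows from scaling.

Several ingredients are borrowed. The dyadic decomposition in $\eta$ and the use of second-layer weights come from \cite{mm_n32,martini_hr}. Subordination to $e^{-zL}$ is standard (see, e.g., \cite{dos}), and the removal of a fixed loss by interpolation with an unweighted estimate goes back to \cite{mauceri_meda}. Mehler's formula at complex time is used in \cite{mm_gafa} to prove lower bounds. Complex central frequencies and partial fraction expansions are familiar in the study of real-time heat kernels and distances on $2$-step groups (see, e.g., \cite{gaveau,li}). Closest to our argument is \cite[\S2.1]{yang}, which combines the same subordination with Mehler's formula on an arbitrary $2$-step group. It contains a version of our Lemma~\ref{lem:plancherel}, and shows that each $\eta$-derivative costs at most $|z|^2$. That cost corresponds to the threshold $Q/2$. What we add is the resolvent argument of \S\ref{section:complex}, which lowers it to $\min\{|z|^2,|z|/|\eta|\}$ and so gives $d/2$.

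\section{The general setting}\label{section:setting}

Let $G$ be a $2$-step stratified group. Thus its Lie algebra is $\lie{g}=\fst\oplus\ctr$, where $[\fst,\fst]=\ctr\ne\{0\}$ and $[\lie{g},\ctr]=\{0\}$. We use exponential coordinates $(x,u)\in\fst\times\ctr$ and put
\[
n=\dim\fst,\qquad m=\dim\ctr,\qquad d=n+m,\qquad Q=n+2m.
\]
Note that $n\ge2$. Fix an inner product on $\fst$ and an orthonormal basis $X_1,\dots,X_n$. Regarding the $X_j$ as left-invariant vector fields, set $L=-\sum_j X_j^2$. Each $\eta\in\ctr^*$ determines a real skewsymmetric $n\times n$ matrix $J_\eta$ by
\[
\langle J_\eta x,x'\rangle=\eta([x,x']),\qquad x,x'\in\fst\cong\R^n.
\]

\begin{assR}
The matrices $J_\eta$, $\eta\in\ctr^*\setminus\{0\}$, all have the same rank.
\end{assR}

This condition does not depend on the inner product. It holds on M\'etivier groups, where the rank is $n$ by definition, and on $\Heis_{d_1,d_2}$, where the rank is $2d_1$.

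\begin{thm}\label{thm:main}
Assume \AssR, and let $s>d/2$. If $F:\R\to\C$ is a Borel function with $\|F\|_{MW_2^s}<\infty$, then $F(L)$ has weak type $(1,1)$ and is bounded on $L^p(G)$ for $1<p<\infty$.
\end{thm}

In \cite[Theorem 2]{martini_hr} the same conclusion is reached under the following Assumption \AssA, where $\ctr$ is the center of $\lie{g}$ and $\fst$ is a complement. The space $\fst$ is an orthogonal sum of subspaces $\fst_j$ preserved by every $J_\eta$, and for $\eta\ne0$ the restriction of $J_\eta^2$ to $\fst_j$ has exactly one nonzero eigenvalue, of multiplicity $2r_j$ independent of $\eta$. In that case $J_\eta$ has rank $2\sum_j r_j>0$ for all $\eta\ne0$. So $[\fst,\fst]=\ctr$ and \AssR\ holds.

We use the same general reduction as \cite{martini_hr}. It is a consequence of Calder\'on--Zygmund theory and is valid on every $2$-step stratified group: \emph{if the estimate \eqref{eq:l1} below holds for all $s>d/2$ and all $F$ supported in $[-1,1]$, then the conclusion of Theorem~\ref{thm:main} holds for all $s>d/2$}. See \cite[Theorem 4.6]{martini_joint}, and \cite[Theorem 3]{mm_gafa} for this formulation. Our task is therefore to prove the next statement.

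\begin{prp}\label{prp:l1}
Assume \AssR, and let $s>d/2$. Every $F\in W_2^s$ with $\supp F\subseteq[-1,1]$ satisfies
\begin{equation}\label{eq:l1}
\|\Kern_{F(L)}\|_1\le C_s\|F\|_{W_2^s},
\end{equation}
where $\Kern_{F(L)}$ is the convolution kernel of $F(L)$.
\end{prp}

Throughout, constants may depend on $G$ and $L$. Matrices act on $\C^n$ with its Hermitian product $\langle\cdot,\cdot\rangle$, and $\|\cdot\|$ is the operator norm. We extend the injective map $\eta\mapsto J_\eta$ complex-linearly to the complexification $\ctr^*_\C$, and equip this space with the norm
\[
|\zeta|=\|J_\zeta\|.
\]
The letters $\xi\in\R^n$ and $\eta\in\ctr^*$ always denote real vectors, while $\zeta\in\ctr^*_\C$ may be complex.

\section{The joint functional calculus}\label{section:calculus}

In this section we recall some standard facts. Assumption \AssR\ is not needed until \S\ref{section:complex}.

Let $\vecU=-i\nabla_u$, so that $\chi(\vecU)$ is the Fourier multiplier in $u$ with symbol $\chi(\eta)$. The operator $L$ and the components of $\vecU$ have a joint spectral resolution, and real polynomials in them are essentially selfadjoint on the Schwartz class \cite[\S3]{martini_spectral}. If $X,Y\in\fst$ are orthonormal and $\phi$ is a Schwartz function, then
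\[
|\langle[X,Y]\phi,\phi\rangle|\le2\|X\phi\|_2\|Y\phi\|_2\le\langle L\phi,\phi\rangle.
\]
Hence $\langle J_\eta X,Y\rangle\le\lambda$ at each point $(\lambda,\eta)$ of the joint spectrum. Maximizing over $X$ and $Y$ gives
\begin{equation}\label{eq:spectrum}
|\eta|\le\lambda\quad\text{on the joint spectrum of $(L,\vecU)$.}
\end{equation}

For $\re z>0$ let $p_z=\Kern_{e^{-zL}}$. The heat kernel $p_1$ is a Schwartz function \cite{folland_stein}. By left-invariance, for bounded Borel $f$,
\begin{equation}\label{eq:kernel}
\Kern_{f(L)e^{-L}}=f(L)p_1;\qquad\text{in particular}\quad p_{1-it}=e^{itL}p_1\quad(t\in\R).
\end{equation}

Mehler's formula (\cite[Corollary (5.5)]{cygan}; see also \cite[Proposition 4]{mm_gafa}) states that, for $z>0$,
\[
\int_\ctr p_z(x,u)\,e^{-i\eta(u)}\,du
=\det\Bigl(\frac{J_\eta}{4\pi\sin zJ_\eta}\Bigr)^{1/2}
\exp\Bigl(-\frac14\,x^\top\frac{J_\eta}{\tan zJ_\eta}\,x\Bigr).
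\]
Taking the Fourier transform of this Gaussian, we find that the Euclidean Fourier transform of $p_z$ in all the variables is
\begin{equation}\label{eq:mehler}
\hat p_z(\xi,\eta)=(\det\cos zJ_\eta)^{-1/2}\exp\bigl(-\xi^\top\Theta_z(\eta)\,\xi\bigr),
\qquad \Theta_z(\eta)=\frac{\tan zJ_\eta}{J_\eta}.
\end{equation}
Here the first factor means $\prod_j(\cosh zb_j)^{-1}$, where $\pm ib_j$ are the nonzero eigenvalues of $J_\eta$; it is continuous in $(z,\eta)$. By analytic continuation, \eqref{eq:mehler} holds whenever $\re z>0$.

The matrix $\Theta_z(\eta)$ is symmetric and normal. Its eigenvalues have the form $b^{-1}\tanh zb$ with $0\le b\le|\eta|$, which is read as $z$ if $b=0$. For $0\le b\le2$ and real $y$ we have
\[
\re\tanh(b+iy)=\frac{\sinh2b}{\cosh2b+\cos2y}\ge\tanh b\ge\frac b3 .
\]
Therefore
\begin{equation}\label{eq:positive}
\re\langle\Theta_z(\eta)\xi,\xi\rangle\ge|\xi|^2/3\qquad\text{if $\re z=1$ and $|\eta|\le2$.}
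\end{equation}

Finally, let $\Lambda=\pi(\Z+\frac12)$. The partial fraction expansion of the tangent reads $\tau^{-1}\tan\tau=\sum_{k\in\Lambda}k^{-2}(1-\tau/k)^{-1}$. It exhibits $\Theta_z$ as an average of resolvents:
\begin{equation}\label{eq:average}
\Theta_z(\zeta)=\sum_{k\in\Lambda}k^{-2}R_z(\zeta/k),
\qquad R_z(\zeta)=(z^{-1}-J_\zeta)^{-1},
\qquad\sum_{k\in\Lambda}k^{-2}=1.
\end{equation}
This holds for complex $\zeta$ too, as long as $zJ_\zeta$ has no eigenvalue in $\Lambda$.

\section{An unweighted Plancherel estimate}\label{section:plancherel}

Restricting the central frequency to a convex set gains the square root of its measure. This depends only on homogeneity; compare \cite[Lemma 2.2]{yang}, where a similar bound is obtained by averaging over dilations.

\begin{lem}\label{lem:plancherel}
Let $\Omega\subseteq\ctr^*$ be compact and convex, with $0\in\Omega$ and Lebesgue measure $|\Omega|$. For all bounded Borel functions $f\in L^2(\R)$,
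\[
\|\one_\Omega(\vecU)f(L)p_1\|_2\le C\,|\Omega|^{1/2}\|f\|_2 .
\]
\end{lem}
\begin{proof}
Set $\sigma_\Omega(\lambda)=\|\one_\Omega(\vecU)\Kern_{\one_{[0,\lambda]}(L)}\|_2^2$. By \eqref{eq:kernel} and the spectral theorem, $\sigma_\Omega$ is nondecreasing and
\begin{equation}\label{eq:stieltjes}
\|\one_\Omega(\vecU)f(L)p_1\|_2^2=\int_{[0,\infty)}|f(\lambda)|^2e^{-2\lambda}\,d\sigma_\Omega(\lambda).
\end{equation}
Since $\hat p_1$ is a Schwartz function, $\sigma_\Omega(1)\le e^2\|\one_\Omega(\vecU)p_1\|_2^2\le C|\Omega|$. The dilations $(x,u)\mapsto(t^{1/2}x,tu)$ give $\sigma_{t\Omega}(t\lambda)=t^{Q/2}\sigma_\Omega(\lambda)$ for $t>0$, and so
\[
\sigma_\Omega(\lambda)=\lambda^{Q/2}\sigma_{\Omega/\lambda}(1)\le C\lambda^{n/2}|\Omega|.
\]
In particular $d\sigma_\Omega$ has no mass at $0$. If $t>1$, then $\Omega\subseteq t\Omega$, whence
\[
0\le\sigma_\Omega(t\lambda)-\sigma_\Omega(\lambda)\le(t^{Q/2}-1)\,\sigma_\Omega(\lambda).
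\]
Thus $\sigma_\Omega$ is locally Lipschitz on $(0,\infty)$, with $\sigma_\Omega'(\lambda)\le C\lambda^{n/2-1}|\Omega|$ almost everywhere. As $n\ge2$, the function $\lambda^{n/2-1}e^{-2\lambda}$ is bounded, and the lemma follows from \eqref{eq:stieltjes}.
\end{proof}

\section{From real to complex}\label{section:complex}

In this section we assume \AssR. It enters only through the following piece of linear algebra.

\begin{lem}\label{lem:rank}
There is $\kappa\in(0,1]$ with the following property. If $\tau\in\C$, $0<|\tau|\le\kappa|\eta|$ and $|\zeta-\eta|\le\kappa|\eta|$, then $\tau-J_\zeta$ is invertible and
\[
\|(\tau-J_\zeta)^{-1}-(\tau-J_\eta)^{-1}\|\le\frac{|\zeta-\eta|}{\kappa\,|\tau|\,|\eta|}.
\]
\end{lem}
\begin{proof}
Let $\nu$ be the common dimension of the kernels of the $J_\eta$, $\eta\ne0$. Such a matrix is diagonalizable. Hence $\det(\tau-J_\eta)$ vanishes to order exactly $\nu$ at $\tau=0$, and $\tau(\tau-J_\eta)^{-1}$ stays bounded as $\tau\to0$. By Cramer's rule, $\tau\adj(\tau-J_\eta)$ vanishes to order at least $\nu$, where $\adj$ denotes the adjugate matrix. The coefficients of the powers of $\tau$ are polynomials in $\eta$, so those which vanish for all real $\eta\ne0$ vanish identically. Thus
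\[
\det(\tau-J_\zeta)=\tau^\nu q(\tau,\zeta),\qquad
\tau\adj(\tau-J_\zeta)=\tau^\nu P(\tau,\zeta),
\]
where $q$ and the entries of $P$ are polynomials, and $q(0,\eta)\ne0$ for real $\eta\ne0$.

It follows that $\tau(\tau-J_\zeta)^{-1}=P/q$ extends to a Lipschitz function on a complex neighborhood of the compact set $\{(0,\eta):|\eta|=1\}$. This proves the lemma for $|\eta|=1$. In general, divide $\tau$, $\zeta$ and $\eta$ by $|\eta|$.
\end{proof}

From now on $\re z=1$, so that $|z|\ge1$ and $\re z^{-1}=|z|^{-2}$. Since $J_\eta$ is skewadjoint, $R_z(\eta)$ exists and is normal, and
\begin{equation}\label{eq:real}
\|R_z(\eta)\|\le|z|^2,\qquad
\re\langle R_z(\eta)\xi,\xi\rangle=|z|^{-2}|R_z(\eta)\xi|^2 .
\end{equation}
To check the identity, substitute $\xi=(z^{-1}-J_\eta)v$. We show that much of \eqref{eq:real} survives on the complex ball
\[
B_z(\eta)=\Bigl\{\zeta\in\ctr^*_\C:|\zeta-\eta|<\frac\kappa8\max\Bigl\{\frac1{|z|^2},\frac{|\eta|}{|z|}\Bigr\}\Bigr\}.
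\]

\begin{lem}\label{lem:resolvent}
If $\re z=1$ and $\zeta\in B_z(\eta)$, then $R_z(\zeta)$ exists, $\|R_z(\zeta)\|\le2|z|^2$, and
\[
\re\langle R_z(\zeta)\xi,\xi\rangle\ge\tfrac34\re\langle R_z(\eta)\xi,\xi\rangle-\tfrac18|\xi|^2
\qquad\text{for all $\xi\in\R^n$.}
\]
\end{lem}
\begin{proof}
Write $R=R_z(\eta)$. If $\kappa|\eta||z|\ge1$, then $|\zeta-\eta|\le\kappa|\eta|/(8|z|)$. Lemma~\ref{lem:rank} with $\tau=1/z$ gives $\|R_z(\zeta)-R\|\le1/8$, and both bounds follow from \eqref{eq:real}.

If $\kappa|\eta||z|<1$, then $D=J_\zeta-J_\eta$ has norm at most $1/(8|z|^2)$, so $\|RD\|\le1/8$. Hence $R_z(\zeta)=(1-RD)^{-1}R$ exists and has norm at most $2|z|^2$. Moreover $R_z(\zeta)-R=RD(1-RD)^{-1}R$, and $|R^*\xi|=|R\xi|$ by normality. By \eqref{eq:real},
\[
|\langle(R_z(\zeta)-R)\xi,\xi\rangle|\le2\|D\|\,|R\xi|^2\le\tfrac14\re\langle R\xi,\xi\rangle.\qedhere
\]
\end{proof}

Averaging these bounds gives the estimates we need for the heat kernel.

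\begin{prp}\label{prp:derivatives}
If $\re z=1$, $\xi\in\R^n$ and $|\eta|\le2$, then, for all $\alpha\in\N^n$ and $\beta\in\N^m$,
\begin{align}
|\partial_\eta^\beta\hat p_z(\xi,\eta)|&\le C_\beta\,|z|^n\min\{|z|^2,|z|/|\eta|\}^{|\beta|}\,e^{-|\xi|^2/8},\label{eq:deta}\\
|\partial_\xi^\alpha\hat p_z(\xi,\eta)|&\le C_\alpha\,|z|^{n+|\alpha|}\,e^{-|\xi|^2/8}.\label{eq:dxi}
\end{align}
\end{prp}
\begin{proof}
If $\zeta\in B_z(\eta)$ and $k\in\Lambda$, then $\zeta/k\in B_z(\eta/k)$, because $|k|\ge1$. So Lemma~\ref{lem:resolvent} applies to every term of \eqref{eq:average}. It shows that, on $B_z(\eta)$, the matrix $zJ_\zeta$ has no eigenvalue in $\Lambda$, the function $\Theta_z$ is holomorphic, and $\|\Theta_z(\zeta)\|\le2|z|^2$. Together with \eqref{eq:positive}, it also gives
\[
\re\langle\Theta_z(\zeta)\xi,\xi\rangle\ge\tfrac34\re\langle\Theta_z(\eta)\xi,\xi\rangle-\tfrac18|\xi|^2\ge\tfrac18|\xi|^2 .
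\]
Since $\Lambda$ is the zero set of the cosine, $\det\cos zJ_\zeta$ does not vanish on the convex set $B_z(\eta)$. Hence the square root in \eqref{eq:mehler} extends holomorphically to that set. There $|\zeta|\le3$, so the matrix
\[
(\cos zJ_\zeta)^{-2}=1+(J_\zeta\Theta_z(\zeta))^2
\]
has norm at most $C|z|^4$, and $|\det\cos zJ_\zeta|^{-1/2}\le C|z|^n$. Thus $\hat p_z(\xi,\cdot)$ extends to a holomorphic function on $B_z(\eta)$ bounded by $C|z|^ne^{-|\xi|^2/8}$. Cauchy's inequalities give \eqref{eq:deta}.

For \eqref{eq:dxi}, put $\Theta=\Theta_z(\eta)$ and $\gamma=\re\langle\Theta\xi,\xi\rangle$. By \eqref{eq:average}, \eqref{eq:real} and convexity, $\|\Theta\|\le|z|^2$ and $|\Theta\xi|^2\le|z|^2\gamma$. Hence, if $h\in\C^n$ and $|h|\le1/|z|$,
\[
\re\bigl[(\xi+h)^\top\Theta\,(\xi+h)\bigr]\ge\gamma-2\sqrt\gamma-1\ge\gamma/2-3\ge|\xi|^2/6-3 .
\]
So $|\hat p_z(\xi+h,\eta)|\le C|z|^ne^{-|\xi|^2/8}$, and Cauchy's inequalities in $h$ complete the proof.
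\end{proof}

It remains to combine Proposition~\ref{prp:derivatives} with Lemma~\ref{lem:plancherel}.

\begin{proof}[Proof of Proposition~\ref{prp:l1}]
Let $f(\lambda)=e^\lambda F(\lambda)$. Then $\|f\|_{W_2^s}\le C_s\|F\|_{W_2^s}$, and $\hat f\in L^1(\R)$ because $s>1/2$. For $T=2,4,8,\dots$ define
\[
f_T(\lambda)=\frac1{2\pi}\int_{I_T}\hat f(t)\,e^{it\lambda}\,dt,\qquad I_T=\{t\in\R:T/2\le|1-it|<T\}.
\]
Then $f=\sum_Tf_T$ uniformly, and
\begin{equation}\label{eq:fT}
\|f_T\|_2\le C_sT^{-s}\|F\|_{W_2^s},\qquad\int_{I_T}|\hat f(t)|\,dt\le CT^{1/2}\|f_T\|_2 .
\end{equation}

Fix $\chi\in C_c^\infty(\ctr^*)$, equal to $1$ where $|\eta|\le1$ and supported where $|\eta|<2$. For each $T$ write $\chi=\sum_M\chi_{T,M}$, where $M$ runs over $1,\frac12,\frac14,\dots,\frac1T$ and
\[
\chi_{T,M}(\eta)=\begin{cases}\chi(\eta/M)-\chi(2\eta/M)&\text{if $M>1/T$,}\\ \chi(\eta/M)&\text{if $M=1/T$.}\end{cases}
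\]
We have $|\partial^\beta\chi_{T,M}|\le C_\beta M^{-|\beta|}$, and
\begin{equation}\label{eq:support}
|\eta|\le2M\quad\text{and}\quad\min\{T^2,T/|\eta|\}\le2T/M\qquad\text{on $\supp\chi_{T,M}$.}
\end{equation}
Since $\supp f\subseteq[-1,1]$, it follows from \eqref{eq:spectrum} and \eqref{eq:kernel} that, in $L^2(G)$,
\[
\Kern_{F(L)}=\chi(\vecU)f(L)p_1=\sum_T\sum_MK_{T,M},\qquad K_{T,M}=\chi_{T,M}(\vecU)f_T(L)p_1 .
\]

Fix one piece $K=K_{T,M}$. Lemma~\ref{lem:plancherel}, with $\Omega=\{|\eta|\le2M\}$, gives
\begin{equation}\label{eq:size}
\|K\|_2\le CM^{m/2}\|f_T\|_2 .
\end{equation}
On the other hand, by \eqref{eq:kernel},
\[
\hat K(\xi,\eta)=\frac{\chi_{T,M}(\eta)}{2\pi}\int_{I_T}\hat f(t)\,\hat p_{1-it}(\xi,\eta)\,dt .
\]
By Leibniz' rule, Proposition~\ref{prp:derivatives}, \eqref{eq:fT} and \eqref{eq:support},
\[
T^{-|\alpha|}|\partial_\xi^\alpha\hat K|+(M/T)^{|\beta|}|\partial_\eta^\beta\hat K|
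\le C_{\alpha,\beta}\,T^{n+1}\|f_T\|_2\,e^{-|\xi|^2/8}\,\one_\Omega(\eta).
\]
Set $w(x,u)=1+|x|/T+M|u|/T$, where $|u|$ is any fixed norm on $\ctr$. The Euclidean Plancherel theorem now yields, for every $N\in\N$,
\begin{equation}\label{eq:location}
\|w^NK\|_2\le C_N\,T^{n+1}M^{m/2}\|f_T\|_2 .
\end{equation}

The loss $T^{n+1}$ does not depend on $N$, and $\|w^{-d}\|_2=CT^{d/2}M^{-m/2}$. So for $N>d$ the Cauchy--Schwarz and H\"older inequalities, with \eqref{eq:size} and \eqref{eq:location}, give
\begin{equation}\label{eq:piece}
\begin{split}
\|K\|_1\le\|w^{-d}\|_2\,\|w^dK\|_2
&\le\|w^{-d}\|_2\,\|K\|_2^{1-d/N}\|w^NK\|_2^{d/N}\\
&\le C_N\,T^{d/2+(n+1)d/N}\|f_T\|_2 .
\end{split}
\end{equation}
For each $T$ there are $1+\log_2T$ values of $M$. By \eqref{eq:fT},
\[
\|\Kern_{F(L)}\|_1\le C_{N,s}\,\|F\|_{W_2^s}\sum_T(1+\log_2T)\,T^{d/2+(n+1)d/N-s}.
\]
As $s>d/2$, this dyadic series converges when $N$ is large enough.
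\end{proof}

This completes the proof of Theorems~\ref{thm:hr} and~\ref{thm:main}. The weighted Plancherel estimate of \cite[\S5]{martini_hr}, which has no loss in the Sobolev exponent, has been bypassed: we neither use nor recover it.

\section{Remarks on the assumption and on direct products}

Assumption \AssR\ is strictly weaker than \AssA, already on Heisenberg--Reiter groups. Under \AssA, the nonzero eigenvalues of $-J_\eta^2$ are the polynomials $-\tr(J_\eta^2|_{\fst_j})/(2r_j)$. Now take $\Heis_{2,d_2}$ with $d_2\ge2$, and the inner product on $\fst$ whose sublaplacian is
\[
L=-\sum_{k,j}X_{k,j}^2-Y_1^2-Y_2^2-X_{1,1}^2-(X_{2,1}+X_{2,2})^2 .
\]
Here $J_\eta$ maps the span of the $Y_j$ into the span of the $X_{k,j}$, and conversely. So the nonzero eigenvalues of $-J_\eta^2$ are the two eigenvalues of the quadratic form
\[
|J_\eta(y_1Y_1+y_2Y_2)|^2=(y_1^2+y_2^2)\sum_k\eta_k^2+\eta_1^2y_1^2+\eta_2^2(y_1+y_2)^2 .
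\]
The square of their difference is $\eta_1^4+4\eta_2^4$, which is not the square of a polynomial. Thus \AssA\ fails, whereas Theorem~\ref{thm:hr} applies.

A direct product of two $2$-step groups does not satisfy \AssR. The proof above nevertheless carries over, and gives the following form of the product theorem of \cite[\S6]{martini_hr}.

\begin{thm}
Let $G=G_1\times\dots\times G_l$, where each factor is either a Euclidean space or a $2$-step stratified group satisfying \AssR. Let $L$ be a sum of homogeneous sublaplacians, one on each factor. If $\|F\|_{MW_2^s}<\infty$ for some $s>(\dim G)/2$, then $F(L)$ has weak type $(1,1)$ and is bounded on $L^p(G)$ for $1<p<\infty$.
\end{thm}
\begin{proof}
If all the factors are Euclidean, this is the classical Mihlin--H\"ormander theorem. Otherwise we absorb the Euclidean factors into the first layer of another factor, which does not change the ranks of its matrices $J_\eta$. We may thus assume that every $G_j$ satisfies \AssR. Let $m_j$ be the dimension of its second layer, and write $u_j,\eta_j$ for the corresponding components of $u,\eta$.

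The reduction in \S\ref{section:setting} and the results of \S\S\ref{section:calculus}--\ref{section:plancherel} apply to $G$, and $|\eta|=\max_j|\eta_j|$. The function $\hat p_z$ is the tensor product of the corresponding functions for the $G_j$, each of which satisfies Proposition~\ref{prp:derivatives}. Choose cutoffs $\chi^{(j)}_{T,M_j}$ on each factor as before. In the proof of Proposition~\ref{prp:l1}, replace $\chi_{T,M}$, $\Omega$ and $w$ by
\[
\prod_j\chi^{(j)}_{T,M_j}(\eta_j),\qquad\prod_j\{|\eta_j|\le2M_j\},\qquad1+\frac{|x|}T+\sum_j\frac{M_j|u_j|}T,
\]
where $M_1,\dots,M_l\in\{1,\frac12,\dots,\frac1T\}$. Then $M^m$ becomes $\prod_jM_j^{m_j}$ in \eqref{eq:size}, in \eqref{eq:location} and in the value of $\|w^{-d}\|_2$, so \eqref{eq:piece} is unchanged. There are now $(1+\log_2T)^l$ pieces for each $T$, and the final series still converges.
\end{proof}

\end{document}
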